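\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\jf}{\mathbf{j}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Mixing Discrete Horocycles at a Polynomial Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the unipotent mixing conjecture with a power-saving error term. For every modulus $q$ and all units $b_1,\ldots,b_k$ modulo $q$, the points
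\[\left\{\left(\frac{b_1a+i}{q},\ldots,\frac{b_ka+i}{q}\right) : a \in \Z/q\Z\right\}\]
equidistribute in a product of $k$ modular surfaces at a rate that is polynomial in the least height of the ratios of the $b_j$. We give applications to sparse equidistribution, to the congruence $x_1x_2 \equiv bx_3x_4 \pmod{q}$ below the square root of the modulus, and to twisted moments of modular $L$-functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equidistribution}

Let $G \coloneqq \SL_2(\R)$, $\Gamma \coloneqq \SL_2(\Z)$, and $X \coloneqq \Gamma \backslash G$, and let $\mu$ be the invariant probability measure on $X$. For a positive integer $q$ and a real number $t$, put
\[x_q(t) \coloneqq \Gamma u(t/q) d(1/q), \qquad \text{where} \quad u(t) \coloneqq \begin{pmatrix} 1 & t \\ 0 & 1 \end{pmatrix}, \quad d(y) \coloneqq \begin{pmatrix} y^{1/2} & 0 \\ 0 & y^{-1/2} \end{pmatrix}.\]
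This point lies above $(t+i)/q$ on the modular surface and depends only on $t$ modulo $q$. The points $x_q(a)$ with $a \in \Z/q\Z$ form a \emph{discrete horocycle}. When $q$ is prime, they make up all but one point of a Hecke orbit, and so they equidistribute in $X$ with a power saving in $q$.

We measure rates of equidistribution against bounded Lipschitz functions. We give $X$ the metric induced by a left-invariant Riemannian metric on $G$, give $X^k$ the sum metric, and write $\|F\|$ for the supremum of $|F|$ plus the Lipschitz constant of $F$.

\subsection{Mixing}

A unit $b$ modulo $q$, with inverse $\overline{b}$, permutes the discrete horocycle via $a \mapsto ba$. The mixing problem asks when $x_q(a)$ and $x_q(ba)$ become independent. The obstruction is measured by the height
\[s_q(\alpha) \coloneqq \min_{(m,n) \in \Z^2 \setminus \{(0,0)\}} \max\{|m|,|m\alpha - nq|\},\]
which we define for all real $\alpha$. It is even, has period $q$, and satisfies $1 \leq s_q(\alpha) \leq \sqrt{q}$ and $s_q(\overline{b}) = s_q(b)$. The pairs $(x_q(a),x_q(ba))$ lie on finitely many translated Hecke correspondences of total volume $s_q(b)^{O(1)}$, so a power of $s_q(b)$ is the best saving that one can hope for.

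Blomer and Michel \cite{BM23} proved that these pairs equidistribute as $s_q(b) \to \infty$ with $q$ prime, and they deduced the same for any number of factors. This is the unipotent analogue of the mixing conjecture of Michel and Venkatesh for CM points \cite{MV06}. Assing \cite{Ass24} extended the case of two factors to all moduli. Both proofs use the classification of joinings of Einsiedler and Lindenstrauss \cite{EL19} and give no rate in general. For two factors, Blomer and Michel obtain a power saving when $s_q(b) \leq q^{9/32 - \e}$. In the remaining range, which contains almost every $b$, they save a power of $\log q$, for cuspidal test functions and under the Ramanujan conjecture. They leave open whether the effective theorem of Lindenstrauss, Mohammadi, and Wang on unipotent flows \cite{LMW26} can be brought to bear on the discrete problem \cite[Section 1.1]{BM23}. We show that it can, and obtain a power saving in all ranges.

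\begin{theorem}
\label{thm:mixing}
For each $k \geq 2$, there exists $\delta = \delta(k) > 0$ with the following property. Let $q \geq 1$, let $b_1,\ldots,b_k \in (\Z/q\Z)^{\times}$, let $\xi_1,\ldots,\xi_k \in \R$, and let $F$ be a bounded Lipschitz function on $X^k$. Write
\[s \coloneqq \min_{i \neq j} s_q(b_i \overline{b_j}), \qquad \mathbf{x}(a) \coloneqq (x_q(b_1a + \xi_1),\ldots,x_q(b_ka + \xi_k)).\]
\begin{enumerate}[leftmargin=*]
\item[\emph{(1)}] We have that
\[\frac{1}{q} \sum_{a \in \Z/q\Z} F(\mathbf{x}(a)) = \int_{X^k} F \, d\mu^{\otimes k} + O_k\left(\|F\| s^{-\delta}\right).\]
\item[\emph{(2)}] For every $\e > 0$, we have that
\[\frac{1}{\varphi(q)} \sum_{a \in (\Z/q\Z)^{\times}} F(\mathbf{x}(a)) = \int_{X^k} F \, d\mu^{\otimes k} + O_{k,\e}\left(\|F\| q^{\e} s^{-\delta}\right).\]
\end{enumerate}
\end{theorem}

Even without the rate, part (1) goes beyond \cite{Ass24} when $k \geq 3$, since the moduli there must then be coprime to two fixed primes. Part (2) removes the hypothesis on the number of prime factors of $q$ that is imposed there when $s \geq q^{\e}$. For CM points, mixing was proved conditionally by Khayutin \cite{Kha19} and by Blomer, Brumley, and Khayutin \cite{BBK22}; a recent preprint of Kim \cite{Kim26} gives an unconditional proof without a rate.

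The curve $t \mapsto (x_q(t),x_q(bt))$ is far too long to be sampled at the integers, so \cite{LMW26} does not apply to it directly. We use instead the fact that the two coordinates are deterministic in different directions. As $j$ runs up to $L$, the points $x_q(b(a + j\overline{b}))$ follow a horocycle orbit, and so they form one of only $L^{O(1)}$ patterns. The points $x_q(a + j\overline{b})$, on the other hand, behave as though they were independent. A high moment then shows that the latter rarely correlate with any of these patterns; this is the mechanism by which Chowla's conjecture implies Sarnak's \cite{Sar11}. We obtain the independence of two such points from \cite{LMW26}, and pass from two points to many by a second use of the same mechanism.

\subsection{Sparse Equidistribution}

Michel and Venkatesh also conjecture that orbits of subgroups of polynomial size in the class group equidistribute \cite[Conjecture 1]{MV06}. In our setting, this concerns the measures
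\[\mu_{cH} \coloneqq \frac{1}{\# H} \sum_{h \in H} \delta_{x_q(ch)}\]
attached to cosets $cH$ in $(\Z/q\Z)^{\times}$. We prove that almost every coset equidistributes with a power saving, however small the subgroup is.

\begin{theorem}
\label{thm:sparse}
There exists $\delta > 0$ such that for every prime $q$ and every subgroup $H$ of $\F_q^{\times}$,
\[\frac{1}{q-1} \sum_{c \in \F_q^{\times}} \sup_{\|\phi\| \leq 1} \left|\mu_{cH}(\phi) - \mu(\phi)\right| \ll (\# H)^{-\delta}.\]
\end{theorem}

The theorem of Blomer and Michel shows only that this average tends to zero as $\# H \to \infty$.

\subsection{Small Solutions of Congruences}

By Thue's lemma, every unit modulo $q$ is a quotient of two integers of size at most $\sqrt{q}$. Allowing two factors in both the numerator and the denominator ought to give much smaller solutions. However, the fourth moment of character sums (see \cite{ACZ96}) again stops at $\sqrt{q}$, while qualitative mixing gives only $o(\sqrt{q})$. A polynomial rate lets us test against shrinking neighbourhoods of the cusp and so lower the exponent.

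\begin{theorem}
\label{thm:congruence}
There exists $\delta > 0$ such that for all sufficiently large $q$ and every $b \in (\Z/q\Z)^{\times}$, the congruence
\[x_1 x_2 \equiv b x_3 x_4 \pmod{q}\]
has a solution in integers with $1 \leq |x_1|,|x_2|,|x_3|,|x_4| \leq q^{\frac{1}{2} - \delta}$.
\end{theorem}

Signs must be allowed, as the case $b = -1$ shows.

\subsection{Twisted Moments}

Fix a holomorphic Hecke eigenform $f$ for $\Gamma$ that is cuspidal. For $q$ prime, let
\[\mathcal{M}_f(b;q) \coloneqq \frac{1}{q-1} \sum_{\substack{\chi \bmod q \\ \chi \neq \chi_0}} \left|L\left(\frac{1}{2},f \otimes \chi\right)\right|^2 \chi(b).\]
Kowalski, Michel, and Sawin \cite{KMS17} proved that $\mathcal{M}_f(1;q)$ is a linear polynomial in $\log q$ up to a power saving, and an asymptotic formula is known whenever $s_q(b)$ is at most a small power of $q$ \cite{BFKMMS23}. We treat all other twists.

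\begin{theorem}
\label{thm:moment}
For each $\sigma > 0$, there exists $\delta > 0$ such that $\mathcal{M}_f(b;q) \ll_{f,\sigma} q^{-\delta}$ for all primes $q$ and all $b \in \F_q^{\times}$ with $s_q(b) \geq q^{\sigma}$.
\end{theorem}

For example, fix an odd integer $\ell$ and let $q \equiv 1 \pmod{\ell}$. If $b^{\ell} = 1$ and $b \neq 1$, then a congruence $n \equiv bm$ with $0 < |m|,|n| < q$ makes $n^{\ell} - m^{\ell}$ a nonzero multiple of $q$, so that $s_q(b) \geq (q/2)^{1/\ell}$. By orthogonality, the second moment over each coset of the subgroup of $\ell$-th powers of characters therefore obeys the asymptotic formula of \cite{KMS17}, with a power saving. Roots of unity arise in the same way in the work of Blomer, Burungale, Michel, and Min on characters of prime power conductor \cite{BBMM25}, which builds on \cite{BM23}.

\section{Tools}

Test functions are real-valued unless stated otherwise; the complex case follows by linearity. We write $\E_a$ for the average over $a \in \Z/q\Z$ and $\mu(\phi)$ for $\int_X \phi \, d\mu$. We have that
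\begin{equation}
\label{eq:flow}
x_q(t + j) = x_q(t) u(j).
\end{equation}
The norm $\|\cdot\|$ is submultiplicative. Right translation by $u(j)$ increases it by a factor $O(1 + j^2)$, and right translation by $d(y)$ by a factor $O(y + 1/y)$.

For $Y \geq 2$, let $X(Y)$ consist of the points of $X$ whose image in the standard fundamental domain has imaginary part at most $Y$. Its complement has measure $O(1/Y)$. Moreover, for every $\xi \in \R$,
\begin{equation}
\label{eq:cusp}
\#\{a \in \Z/q\Z : x_q(a + \xi) \notin X(Y)\} \leq \frac{3q}{Y}.
\end{equation}
Indeed, if $x_q(t) \notin X(Y)$, then $(mt - nq)^2 + m^2 < Z^2 \coloneqq q/Y$ for some integers $m \geq 1$ and $n$. For each $m \leq Z$, this confines $t$ modulo $q$ to $m$ intervals of length $2Z/m$, and $\sum_{m \leq Z} (2Z + m) \leq 3Z^2$.

By smoothing and truncating, any $\phi$ with $\|\phi\| \leq 1$ agrees on $X(Y)$, up to $O(1/Y)$, with a function in $C_c^{\infty}(X)$ that is bounded by $1$ and whose Sobolev norms are $Y^{O(1)}$. Taking $Y$ to be a small power of the relevant parameter, we may thus replace Sobolev norms by $\|\cdot\|$ in the next two results, at the cost of reducing the exponents. In our use of the second, the cusp is controlled by \eqref{eq:cusp} integrated over $\xi$.

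The first result is quantitative mixing of all orders, due to Bj\"{o}rklund, Einsiedler, and Gorodnik \cite[Theorem 1.1]{BEG20}. For each $n$, there exists $0 < \theta_n < 1$ such that
\begin{equation}
\label{eq:multiple}
\int_X \prod_{i = 1}^{n'} \phi_i(x u(t_i)) \, d\mu(x) = \prod_{i = 1}^{n'} \mu(\phi_i) + O_n\left(K^{-\theta_n}\right)
\end{equation}
whenever $n' \leq n$, $\|\phi_i\| \leq 1$, and the $t_i$ are at mutual distance at least $K \geq 1$.

The second is the following theorem, which we have transcribed from left actions to right actions. Here $G$ acts diagonally on $X^2$.

\begin{theorem}[{Lindenstrauss--Mohammadi--Wang \cite[Theorem 1.1]{LMW26}}]
\label{thm:LMW}
There exist $A,\kappa > 0$ and a Sobolev norm $\mathcal{S}$ such that the following holds. Let $z$ lie in a fixed compact subset of $X^2$, let $R$ be sufficiently large, and let $T \geq R^A$. Then either
\begin{enumerate}[leftmargin=*]
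\item[\emph{(1)}] for all $F \in C_c^{\infty}(X^2)$,
\[\left|\int_0^1 F(z u(-r) d(1/T)) \, dr - \int_{X^2} F \, d\mu^{\otimes 2}\right| \leq \mathcal{S}(F) R^{-\kappa}, \quad \text{or}\]
\item[\emph{(2)}] there is a point $z' \in X^2$ with $\dist(z,z') \leq R^A (\log T)^A/T$ whose orbit $z'G$ is periodic and has volume at most $R$.
\end{enumerate}
\end{theorem}

We next discretise $X$. Let $L \geq 2$ be an integer. The set $X(L)$ lies in the image of the set of $u(x)d(y)g$ with $|x| \leq 1/2$, $1/2 \leq y \leq L$, and $g \in \mathrm{SO}(2)$, so it has an $L^{-3}$-dense subset $\{p_1,\ldots,p_n\}$ with $n \ll L^{10}$. Adjoin one further point $p_0$, call the resulting set $P$, and put
\[\psi_i(x) \coloneqq \max\left\{0,\min\left\{1,2 - L^3 \dist(x,p_i)\right\}\right\}, \quad \chi_{p_i} \coloneqq \psi_i \prod_{i' < i} (1 - \psi_{i'}), \quad \chi_{p_0} \coloneqq \prod_{i = 1}^{n} (1 - \psi_i).\]
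The functions $\chi_p$ form a partition of unity, and
\begin{equation}
\label{eq:sizes}
\# P \ll L^{10}, \qquad \|\chi_p\| \ll L^{13}.
\end{equation}
The \emph{rounding} of a point $x$ is the random point $\widetilde{x}$ that equals $p \in P$ with probability $\chi_p(x)$. When several points are rounded, these random choices are made independently. If $x \in X(L)$, then $\dist(x,\widetilde{x}) \leq 2L^{-3}$. It follows that
\begin{equation}
\label{eq:rounding}
\E\left|\phi(\widetilde{x} u(j)) - \phi(x u(j))\right| \ll \frac{1}{L} \qquad \text{for $\|\phi\| \leq 1$ and $|j| \leq L$,}
\end{equation}
both when $x$ has law $\mu$ and when $x = x_q(ba + \xi)$ with $a$ uniformly distributed and $b$ a unit.

The following inequality removes from an average any factor that displays few patterns.

\begin{lemma}
\label{lem:patterns}
Let $J$ be a finite set. On a finite probability space, let $A_j$, $j \in J$, be real random variables, and let $W$ be a random variable with values in a set of size $N$. Let $w_j$ be complex-valued functions on this set with $|w_j| \leq 1$. Then for every integer $m \geq 1$,
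\[\left(\E\left|\frac{1}{\# J} \sum_{j \in J} A_j w_j(W)\right|\right)^{2m} \leq \frac{N}{(\# J)^{2m}} \sum_{\jf \in J^{2m}} \left|\E(A_{j_1} \cdots A_{j_{2m}})\right|.\]
\end{lemma}

\begin{proof}
Apply H\"{o}lder's inequality, bound the resulting $2m$-th power by its sum over all $N$ possible values of $W$, and expand.
\end{proof}

We call $\jf \in J^{2m}$ \emph{degenerate} if none of its entries occurs exactly once. The proportion of degenerate tuples is $O_m((\# J)^{-m})$.

Our last tool is needed only for Theorem \ref{thm:moment}. The use of expansion in $\SL_2(\F_q)$ for estimates of this kind is due to Shkredov \cite{Shk21}; we include a proof that is uniform in $c$.

\begin{lemma}
\label{lem:expansion}
For each $0 < \gamma \leq 1/4$, there exists $\delta > 0$ with the following property. Let $q$ be a large prime, let $c \in \F_q^{\times}$, and let $H \coloneqq \lceil q^{\gamma} \rceil$. Suppose that $A$ and $B$ are complex-valued functions on $\F_q$, bounded by $1$, that change by at most $\e$ under $a \mapsto a + j$ for all $|j| \leq H$. Then
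\[\frac{1}{q} \sum_{a \in \F_q^{\times}} A(a) B(c\overline{a}) \ll \left|\E_a A(a)\right| + \e + q^{-\delta}.\]
\end{lemma}

\begin{proof}
Extend $A$ and $B$ to $\mathbb{P}^1(\F_q)$ by zero, and put $B^{\ast}(a) \coloneqq B(c/a)$. Let $v(j)$ be the transpose of $u(\overline{c}j)$, so that $c/(v(j)a) = c/a + j$. Let $U$ and $V$ be the self-adjoint operators that average over $u(j)$ and $v(j)$ respectively, with $|j| \leq H$. As $UA = A + O(\e)$ and $VB^{\ast} = B^{\ast} + O(\e)$, it suffices to show that $VU$ has norm $O(q^{-\delta})$ on functions of mean zero.

The operator $UV^2U$ is the action of the symmetric measure $\nu$ that is the law of $u(j_1) v(j_2 + j_3) u(j_4)$, where the $j_i$ are independent and uniform in $[-H,H]$. We claim that each left coset of a proper subgroup $G_0$ of $\SL_2(\F_q)$ has mass at most $1/(2H + 1)$. If $G_0$ contains no nontrivial $u(j)$, then $j_4$ is determined by the coset and the other variables. Otherwise $G_0$ contains every $u(j)$, and hence, being proper, fixes $\infty$; then $j_2$ is determined instead. This proves the claim, and the convolution powers of $\nu$ inherit the same bound.

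Bourgain and Gamburd \cite[Proposition 2]{BG08} show that if a symmetric probability measure $\nu'$ satisfies $\|\nu'\|_{\infty} < q^{-\gamma}$, $\|\nu'\|_2 > q^{-3/2 + \gamma}$, and $(\nu' \ast \nu')(G_0) < q^{-\gamma}$ for all proper $G_0$, then $\|\nu' \ast \nu'\|_2 < q^{-\gamma'} \|\nu'\|_2$ with $\gamma' = \gamma'(\gamma) > 0$. Iterating, we find some $l \ll_{\gamma} 1$ with $\|\nu^{\ast l}\|_2 \leq q^{-5/4}$. The functions of mean zero on $\mathbb{P}^1(\F_q)$ form an irreducible representation of dimension $q$. By the Plancherel formula, each eigenvalue $\lambda$ of $\nu$ on this space satisfies $q\lambda^{2l} \leq q^3 \|\nu^{\ast l}\|_2^2 \leq q^{1/2}$.
\end{proof}

\section{Proofs}

The proof of Theorem \ref{thm:mixing} proceeds through three propositions, which treat two translates, many translates, and finally dilates. In each of them, we may assume that the parameter $S$ is large, since the bounds are otherwise trivial.

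\begin{proposition}
\label{prop:two}
There exists $\eta > 0$ such that if $\|\phi\|,\|\psi\| \leq 1$, $\mu(\phi) = 0$, and $s_q(\xi_1 - \xi_0) \geq S \geq 1$, then
\[\E_a \, \phi(x_q(a + \xi_0)) \psi(x_q(a + \xi_1)) \ll S^{-\eta}.\]
\end{proposition}

\begin{proof}
Write $\alpha \coloneqq \xi_1 - \xi_0$ and $s \coloneqq s_q(\alpha)$. We may assume that $0 \leq \alpha < q$. We first prove that there is some $\eta_0 > 0$ for which
\begin{equation}
\label{eq:continuous}
\frac{1}{q} \int_0^q \phi(x_q(t)) \psi(x_q(t + \alpha)) \, dt = \mu(\phi)\mu(\psi) + O\left(s^{-\eta_0}\right)
\end{equation}
for all $\phi$ and $\psi$ of norm at most $1$, with no condition on their means.

Suppose that $s > (\log q)^{4A}$. We apply Theorem \ref{thm:LMW} with $z = (\Gamma,\Gamma u(\alpha/q))$, $T = q$, and $R = s^{1/(4A + 4)}$. Its first alternative yields \eqref{eq:continuous}. In the second, $z' = (\Gamma g_1,\Gamma g_2)$ with
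\[g \coloneqq g_2 g_1^{-1} = u(\alpha/q) + O\left(s^{1/2}/q\right),\]
and $\Gamma \cap g^{-1} \Gamma g$ has index $O(R)$ in $\Gamma$. Thus $g$ commensurates $\Gamma$, so $\sqrt{N} g$ is a primitive integral matrix for some positive integer $N$. The index is then at least $N$, whence $N \ll R$. The top row $(m,n)$ of $\sqrt{N} g$ satisfies $1 \leq m \ll \sqrt{R}$ and $m\alpha - nq \ll \sqrt{Rs}$. This gives $s \ll s^{5/8}$, which is impossible for large $s$.

Now suppose that $s \leq (\log q)^{4A}$. The minimum defining $s$ is attained at a coprime pair $(m,n)$ with $m \geq 1$. With $\beta \coloneqq \alpha - nq/m$, we have $s = m \max\{1,|\beta|\}$, so that $\max\{m,|\beta|\} \geq \sqrt{s}$. The left-hand side of \eqref{eq:continuous} equals $\int_0^1 \Phi(u(r) d(1/q)) \, dr$, where
\[\Phi(g) \coloneqq \phi(\Gamma g) \psi(\Gamma u(n/m) g u(\beta)).\]
This function has Lipschitz constant $O(s^2)$ and is invariant under $\Gamma \cap u(-n/m) \Gamma u(n/m)$, a group containing $u(1)$ and $\Gamma(m^2)$. Closed horocycles equidistribute on the quotient by this group, by the usual thickening argument \cite[Proposition 2.4.8]{KM96}, and Selberg's spectral gap makes the exponent uniform in $m$. Hence the integral is the mean of $\Phi$ up to $O(s^{O(1)} q^{-c})$ for an absolute constant $c > 0$, and this error is $O(1/s)$. The mean of $\Phi$ is
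\[\int_X \phi(x) (T_m\psi)(x u(\beta)) \, d\mu(x),\]
where $T_m$ is the averaging operator of the double coset $\Gamma d(m^2) \Gamma$. On functions of mean zero, $T_m$ has $L^2$-operator norm $O(m^{-c'})$ for some $c' > 0$ \cite{COU01}. It also preserves means and does not increase $\|\cdot\|$, so that \eqref{eq:multiple} applies when $|\beta| \geq 1$. Using the first fact if $m \geq \sqrt{s}$ and the second if $|\beta| \geq \sqrt{s}$, we obtain \eqref{eq:continuous}.

To pass to the discrete average, we use van der Corput's method, as in \cite[Section 3]{Ven10}. Let $\mu(\phi) = 0$, and put
\[f(t) \coloneqq \phi(x_q(t + \xi_0)) \psi(x_q(t + \xi_1)), \qquad g(\tau) \coloneqq \E_a f(a + \tau).\]
The function $g$ has period $1$ and Lipschitz constant $O(1)$. For any integer $L \geq 1$, the Cauchy--Schwarz inequality gives
\[|g(0)|^3 \ll \int_0^1 g(\tau)^2 \, d\tau \leq \frac{1}{L^2} \sum_{1 \leq j,j' \leq L} \frac{1}{q} \int_0^q f(t + j) f(t + j') \, dt.\]
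By \eqref{eq:flow}, each integral is of the form \eqref{eq:continuous}, with two test functions of norm $O(L^2)$. The first of these has mean $O((1 + |j - j'|)^{-\theta_2})$ by \eqref{eq:multiple}. So $|g(0)|^3 \ll L^{-\theta_2} + L^4 s^{-\eta_0}$, and we take $L = \lfloor s^{\eta_0/5} \rfloor$.
\end{proof}

\begin{proposition}
\label{prop:many}
For each $r \geq 1$, there exists $\eta > 0$ such that if $\|\phi_0\|,\ldots,\|\phi_r\| \leq 1$, $\mu(\phi_0) = 0$, and $s_q(\xi_{\nu} - \xi_0) \geq S \geq 1$ for $1 \leq \nu \leq r$, then
\[\Lambda \coloneqq \E_a \prod_{\nu = 0}^{r} \phi_{\nu}(x_q(a + \xi_{\nu})) \ll_r S^{-\eta}.\]
\end{proposition}

No condition is placed on the differences between $\xi_1,\ldots,\xi_r$. The proof forms a long chain of conditionally independent copies of the correlation, in which only the two ends need to be removed by Lemma \ref{lem:patterns}. Gluing of this kind is familiar from the study of pairwise independent joinings; see \cite{Kin92}.

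\begin{proof}
We use induction on $r$, the case $r = 1$ being Proposition \ref{prop:two}. Let $r \geq 2$, and let $\eta'$ be an admissible exponent for both $1$ and $r - 1$. We fix an integer $m$ and then an integer $t$ by
\[m \coloneqq 40r + 1, \qquad t \coloneqq \lceil m/\theta_{2m} \rceil,\]
and we put
\[K \coloneqq \left\lfloor S^{\eta'/(86r + 1)} \right\rfloor, \qquad L \coloneqq K^2, \qquad J \coloneqq \{K,2K,\ldots,K^2\}.\]
Implied constants may depend on $r$.

\emph{Step 1: rounding.} Choose $a$ uniformly and round the $r + 1$ points $x_q(a + \xi_{\nu})$ at scale $L$. Let $y \in P$ be the rounding for $\nu = 0$, let $z \in P^{r-1}$ be the tuple of roundings for $1 \leq \nu \leq r - 1$, and let $z' \in P$ be the rounding for $\nu = r$. For $j \in J$, define
\[f_j(y) \coloneqq \phi_0(y u(j)), \qquad g_j(z) \coloneqq \prod_{\nu = 1}^{r-1} \phi_{\nu}(z_{\nu} u(j)), \qquad h_j(z') \coloneqq \phi_r(z' u(j)).\]
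Replacing $a$ by $a + j$ and using \eqref{eq:flow} and \eqref{eq:rounding}, we find that
\begin{equation}
\label{eq:Lambdaj}
\Lambda_j \coloneqq \E\left(f_j(y) g_j(z) h_j(z')\right) = \Lambda + O(1/L).
\end{equation}
Let $\widetilde{\mu}$ be the measure on $P$ that gives $p$ the mass $\mu(\chi_p)$. We apply the induction hypothesis to the functions $\chi_p - \mu(\chi_p),\chi_{p_1},\ldots,\chi_{p_{r-1}}$, and sum over all choices of these $r$ points of $P$. By \eqref{eq:sizes}, the law of $(y,z)$ is within
\[\e \ll L^{23r} S^{-\eta'}\]
in $\ell^1$ of the product of $\widetilde{\mu}$ and the law of $z$. The same holds for $(y,z')$, by the case $r = 1$.

\emph{Step 2: the chain.} Let $Z_0$ have the law of $z$. For $1 \leq i \leq t$, draw $(Y_{2i-1},Z_i')$ from the law of $(y,z')$ conditioned on $z = Z_{i-1}$, and then draw $(Y_{2i},Z_i)$ from the law of $(y,z)$ conditioned on $z' = Z_i'$, using fresh randomness each time. Every $Z_i$ has the law of $z$, and every $Z_i'$ has the law of $z'$. By Step 1, the law of each $Y_l$ conditioned on all earlier draws is therefore within $\e$ of $\widetilde{\mu}$ on average. Removing the factors one at a time from the right, we deduce that for any function $F$ on $P$ with $|F| \leq 1$,
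\begin{equation}
\label{eq:iid}
\E\left(F(Y_1) \cdots F(Y_{2t})\right) = \widetilde{\mu}(F)^{2t} + O(\e).
\end{equation}

Define an operator $M_j$, from the $L^2$-space of the law of $z'$ to that of the law of $z$, by
\[(M_j h)(z) \coloneqq \E\left(f_j(y) h(z') \mid z\right).\]
Its adjoint is given by $(M_j^{\ast} g)(z') = \E(f_j(y) g(z) \mid z')$. As $\Lambda_j = \langle h_j,M_j^{\ast} g_j \rangle$, we have that $\Lambda_j^2 \leq \langle M_j M_j^{\ast} g_j,g_j \rangle$. The operator $M_j M_j^{\ast}$ is positive semidefinite and $g_j$ has $L^2$-norm at most $1$, so the spectral theorem and H\"{o}lder's inequality give
\begin{equation}
\label{eq:chain}
\Lambda_j^{2t} \leq \left\langle (M_j M_j^{\ast})^t g_j,g_j \right\rangle = \E\left(g_j(Z_0) g_j(Z_t) \prod_{l = 1}^{2t} f_j(Y_l)\right).
\end{equation}
The chain itself does not depend on $j$.

\emph{Step 3: removing the ends.} We average \eqref{eq:chain} over $j \in J$ and apply Lemma \ref{lem:patterns} with $A_j = \prod_l f_j(Y_l)$ and $W = (Z_0,Z_t)$, which takes $O(L^{20r})$ values. By \eqref{eq:iid},
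\[\left(\frac{1}{K} \sum_{j \in J} \Lambda_j^{2t}\right)^{2m} \ll \frac{L^{20r}}{K^{2m}} \sum_{\jf \in J^{2m}} \left(\widetilde{\mu}(f_{j_1} \cdots f_{j_{2m}})^{2t} + \e\right).\]
By \eqref{eq:rounding},
\[\widetilde{\mu}(f_{j_1} \cdots f_{j_{2m}}) = \int_X \prod_{i = 1}^{2m} \phi_0(x u(j_i)) \, d\mu(x) + O(1/L).\]
If $\jf$ is not degenerate, we merge the factors with equal $j_i$. The remaining times are at mutual distance at least $K$, and one of them carries the single function $\phi_0$, which has mean zero. So the integral is $O(K^{-\theta_{2m}})$ by \eqref{eq:multiple}. Bounding the degenerate tuples trivially, we arrive at
\[\left(\frac{1}{K} \sum_{j \in J} \Lambda_j^{2t}\right)^{2m} \ll K^{40r} \left(K^{-m} + K^{-2t\theta_{2m}} + K^{46r} S^{-\eta'}\right) \ll \frac{1}{K}.\]
Together with \eqref{eq:Lambdaj}, this shows that $\Lambda \ll K^{-1/(4mt)}$.
\end{proof}

\begin{remark}
Effective equidistribution in products of many copies of $\SL_2$ is the subject of work of Lindenstrauss, Mohammadi, and Yang \cite{LMY26}, where a proof of a general theorem is sketched. The argument above needs only the case of two factors.
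\end{remark}

\begin{proposition}
\label{prop:dilates}
For each $r \geq 1$, there exists $\eta > 0$ with the following property. Let $b_0 = 1$, let $b_1,\ldots,b_r \in (\Z/q\Z)^{\times}$, and let $S \geq 1$. Suppose that for each $1 \leq \nu \leq r$,
\[s_q(b_{\nu}) \geq S \quad \text{if $b_{\nu} \neq 1$,} \qquad s_q(\xi_{\nu} - \xi_0) \geq S \quad \text{if $b_{\nu} = 1$.}\]
If $\|\phi_0\|,\ldots,\|\phi_r\| \leq 1$ and $\mu(\phi_0) = 0$, then
\[\Lambda \coloneqq \E_a \, e\left(\frac{ha}{q}\right) \prod_{\nu = 0}^{r} \phi_{\nu}(x_q(b_{\nu} a + \xi_{\nu})) \ll_r S^{-\eta}\]
for $h = 0$. If $b_{\nu} \neq 1$ for some $\nu$, then this bound holds uniformly for all $h \in \Z$.
\end{proposition}

\begin{proof}
We use induction on the number of distinct values other than $1$ among the $b_{\nu}$, treating all $r$ simultaneously. As this number is at most $r$, the exponent obtained depends only on $r$. When there are no such values, the result is Proposition \ref{prop:many}.

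Otherwise, let $b$ be one of these values, and let $\beta$ be an integer representing $\overline{b}$, so that $S \leq s_q(\beta) \leq \sqrt{q}$. Put $S' \coloneqq S^{1/4}$ and $m \coloneqq 10r + 1$, and let $2 \leq L \leq S^{1/4}$ be an integer to be chosen later.

We claim that for each real $\xi$, at most one integer $l$ with $|l| \leq L$ satisfies $s_q(\xi + l\beta) < S'$. If $l$ and $l'$ were two such integers, then we would have
\[n(\xi + l\beta) \in \rho + q\Z, \qquad n'(\xi + l'\beta) \in \rho' + q\Z\]
for some integers $0 < |n|,|n'| < S'$ and real numbers $|\rho|,|\rho'| < S'$. Eliminating $\xi$ shows that $nn'(l - l')\beta \in n'\rho - n\rho' + q\Z$. Hence $s_q(\beta) < 2L{S'}^2 \leq S$, a contradiction.

Call an integer $l$ with $|l| \leq L$ \emph{bad} if $s_q(\xi_{\nu} - \xi_0 + l\beta) < S'$ for some $\nu \geq 0$ with $b_{\nu} = 1$. By the claim, there are at most $r + 1$ bad integers. We may therefore choose greedily a set $J \subset \{1,\ldots,L\}$ with $\# J \geq L/(2r + 3)$ such that no difference of two distinct elements of $J$ is bad.

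Let
\[A(a) \coloneqq \prod_{\nu \, : \, b_{\nu} \neq b} \phi_{\nu}(x_q(b_{\nu} a + \xi_{\nu})),\]
and let $W = (W_{\nu})$ be the tuple of roundings at scale $L$ of the points $x_q(ba + \xi_{\nu})$ with $b_{\nu} = b$. It takes $O(L^{10r})$ values. Replacing $a$ by $a + j\beta$ moves each of these points by $u(j)$. Averaging over $j \in J$ and using \eqref{eq:rounding}, we see that
\[|\Lambda| \leq \E\left|\frac{1}{\# J} \sum_{j \in J} A(a + j\beta) w_j(W)\right| + O\left(\frac{1}{L}\right), \qquad w_j(W) \coloneqq e\left(\frac{hj\beta}{q}\right) \prod_{\nu \, : \, b_{\nu} = b} \phi_{\nu}(W_{\nu} u(j)).\]
By Lemma \ref{lem:patterns}, it remains to bound
\begin{equation}
\label{eq:afterHolder}
\E_a \prod_{i = 1}^{2m} A(a + j_i\beta)
\end{equation}
for $\jf \in J^{2m}$.

Suppose that $j_1$, say, occurs exactly once in $\jf$. Then \eqref{eq:afterHolder} is an average of the type in the proposition, with $h = 0$, with at most $2m(r + 1)$ factors, and with one value fewer among the multipliers. We take $\phi_0(x_q(a + \xi_0 + j_1\beta))$ as the distinguished factor. Every other factor with multiplier $1$ has a shift that differs from this one by $\xi_{\nu} - \xi_0 + (j_i - j_1)\beta$, where $(\nu,i) \neq (0,1)$. This difference has height at least $S'$: by hypothesis if $i = 1$, and by the choice of $J$ if $i \neq 1$. So the induction hypothesis bounds \eqref{eq:afterHolder} by $O(S^{-\eta'})$, for some $\eta' > 0$ independent of $L$. Bounding the degenerate tuples trivially, we obtain
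\[\Lambda \ll \frac{1}{L} + \left(L^{10r} \left(L^{-m} + S^{-\eta'}\right)\right)^{\frac{1}{2m}},\]
and we take $L$ to be a sufficiently small power of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
We prove that if $\|F\| \leq 1$, then uniformly for $h \in \Z$,
\begin{equation}
\label{eq:twisted}
\E_a \, e\left(\frac{ha}{q}\right) \left(F(\mathbf{x}(a)) - \int_{X^k} F \, d\mu^{\otimes k}\right) \ll_k s^{-\delta}.
\end{equation}
The case $h = 0$ is part (1). Part (2) follows by M\"{o}bius inversion, on detecting the conditions $\ell \mid a$, for $\ell \mid q$, with additive characters; this costs a factor $\tau(q) q/\varphi(q) \ll_{\e} q^{\e}$.

We may assume that $s > 1$, so that the $b_i$ are distinct. If $F = \phi_1 \otimes \cdots \otimes \phi_k$, then
\[\prod_{i = 1}^{k} \phi_i - \prod_{i = 1}^{k} \mu(\phi_i) = \sum_{i = 1}^{k} \mu(\phi_1) \cdots \mu(\phi_{i-1}) \left(\phi_i - \mu(\phi_i)\right) \phi_{i+1} \cdots \phi_k.\]
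In the $i$-th term, we replace $a$ by $\overline{b_i} a$ and apply Proposition \ref{prop:dilates} with $r = k - 1$, viewing the constants as functions on $X$. The left-hand side of \eqref{eq:twisted} is therefore $O(s^{-\eta} \prod_i \|\phi_i\|)$.

We replace a general $F$ by
\[\sum_{(p_1,\ldots,p_k) \in P^k} F(p_1,\ldots,p_k) \, \chi_{p_1} \otimes \cdots \otimes \chi_{p_k}.\]
The two functions differ by $O(L^{-3})$ on $X(L)^k$ and by $O(1)$ elsewhere. By \eqref{eq:cusp} and \eqref{eq:sizes}, the left-hand side of \eqref{eq:twisted} is $O(1/L + L^{23k} s^{-\eta})$. We take $L$ to be a small power of $s$.
\end{proof}

From now on, $\delta_0 \leq 1$ denotes an admissible exponent in Theorem \ref{thm:mixing} for $k = 2$.

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
If $\mu(\phi) = 0$, then Theorem \ref{thm:mixing} (1) gives
\[\frac{1}{q-1} \sum_{c \in \F_q^{\times}} \mu_{cH}(\phi)^2 = \frac{1}{\# H} \sum_{h \in H} \frac{1}{q-1} \sum_{c \in \F_q^{\times}} \phi(x_q(c)) \phi(x_q(hc)) \ll \frac{\|\phi\|^2}{\# H} \sum_{h \in H} s_q(h)^{-\delta_0}.\]
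Only $O(S^2)$ residues $h$ satisfy $s_q(h) \leq S$. Taking $S = (\# H)^{1/3}$, we see that the right-hand side is $O(\|\phi\|^2 (\# H)^{-\delta_0/3})$. Moreover, the partition of unity shows that
\[\sup_{\|\phi\| \leq 1} \left|\mu_{cH}(\phi) - \mu(\phi)\right| \ll \frac{1}{L} + \mu_{cH}(X \setminus X(L)) + \sum_{p \in P} \left|\mu_{cH}(\chi_p) - \mu(\chi_p)\right|.\]
By \eqref{eq:cusp}, \eqref{eq:sizes}, and the Cauchy--Schwarz inequality, the average of this over $c$ is $O(1/L + L^{23} (\# H)^{-\delta_0/6})$. We take $L$ to be a small power of $\# H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congruence}]
If $s_q(b) \leq q^{1/4}$, then there is a solution with $x_2 = x_4 = 1$ and $1 \leq |x_1|,|x_3| \leq q^{1/4}$. So we assume that $s_q(b) > q^{1/4}$.

Under the identification of $\Gamma g$ with the lattice $\Z^2 g$, the point $x_q(a)$ corresponds to
\[q^{-1/2} \left\{(v,w) \in \Z^2 : w \equiv av \pmod{q}\right\}.\]
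Let $\rho \coloneqq q^{-\delta_0/100}$, and for a small absolute constant $c > 0$, let
\[\phi(x) \coloneqq \max\{0,c - \dist(x,\Gamma g_0)\}, \qquad g_0 \coloneqq \begin{pmatrix} \rho/2 & \rho/2 \\ 0 & 2/\rho \end{pmatrix}.\]
Every lattice at which $\phi$ is positive contains a vector in $(0,\rho]^2$. We have that $\|\phi\| \ll 1$, and $\mu(\phi) \gg \rho^6$ since the injectivity radius at $\Gamma g_0$ is $\gg \rho^2$. By Theorem \ref{thm:mixing} (1),
\[\E_a \, \phi(x_q(a)) \phi(x_q(ba)) = \mu(\phi)^2 + O\left(q^{-\delta_0/4}\right),\]
which is positive for large $q$. Hence for some $a$, there are positive integers $v_1,w_1,v_2,w_2 \leq \rho\sqrt{q}$ with $w_1 \equiv av_1$ and $w_2 \equiv bav_2 \pmod{q}$. These satisfy $v_1 w_2 \equiv b v_2 w_1 \pmod{q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
We may assume that $\sigma \leq 1/2$. Write $f(z) = \sum_{n \geq 1} \lambda(n) n^{(\kappa - 1)/2} e(nz)$, where $\kappa$ is now the weight of $f$, so that $|\lambda(n)| \leq \tau(n)$. The lift $\phi_f$ of $f$ to $X$ is a complex-valued bounded Lipschitz function of mean zero. For $M > 0$, put
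\[F_M(a) \coloneqq \phi_f(\Gamma u(a/q) d(1/M)) = \sum_{n \geq 1} \frac{\lambda(n)}{\sqrt{n}} \left(\frac{n}{M}\right)^{\frac{\kappa}{2}} e^{-2\pi n/M} e\left(\frac{na}{q}\right).\]
The modularity of $f$ gives
\begin{equation}
\label{eq:modularity}
F_M(a) = i^{\kappa} F_{q^2/M}(-\overline{a}) \qquad \text{for $a \in \F_q^{\times}$.}
\end{equation}
Let $D(a) \coloneqq \int_0^{\infty} F_M(a) \, dM/M$, and let $c_{\kappa} \coloneqq (2\pi)^{-\kappa/2} (\kappa/2 - 1)!$. By the Mellin transform and analytic continuation, $\sum_{a \in \F_q^{\times}} \overline{\chi}(a) D(a)$ is $c_{\kappa} L(1/2,f \otimes \chi)$ times a Gauss sum when $\chi \neq \chi_0$, and is $c_{\kappa} (\sqrt{q} \lambda(q) - 2) L(1/2,f)$ when $\chi = \chi_0$. So by orthogonality,
\[c_{\kappa}^2 \mathcal{M}_f(b;q) = \int_0^{\infty} \int_0^{\infty} I_b(M,N) \, \frac{dM}{M} \, \frac{dN}{N} + O\left(\frac{1}{q}\right), \qquad I_b(M,N) \coloneqq \frac{1}{q} \sum_{a \in \F_q^{\times}} F_M(ba) \overline{F_N(a)}.\]
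The exponential decay of $F_M$ as $M \to 0$ and \eqref{eq:modularity} allow us to restrict to $q^{-1} \leq M,N \leq q^3$. It thus suffices to bound $I_b(M,N)$ by a negative power of $q$, uniformly in this range. As
\[I_b(M,N) = I_{\overline{b}}(q^2/M,q^2/N) = \overline{I_{\overline{b}}(N,M)},\]
we may assume that $MN \leq q^2$ and $M \leq N$. We put $R \coloneqq q^{\sigma\delta_0/10}$ and distinguish three cases.

Suppose first that $MN \leq q^2/R$. We add the term $a = 0$, at a cost of $O(1/q)$, and execute the sum over $a$. This gives
\[I_b(M,N) \ll_{\e} \frac{1}{q} + \frac{q^{\e}}{\sqrt{MN}} \#\left\{1 \leq m \leq Mq^{\e}, \ 1 \leq n \leq Nq^{\e} : n \equiv bm \pmod{q}\right\}.\]
If the pairs being counted span the plane, then there are $O(MNq^{2\e - 1})$ of them. Otherwise, they are multiples of one lattice vector $(m_0,n_0)$ with $m_0 n_0 \geq s_q(b)$, and there are at most $q^{\e} \sqrt{MN/s_q(b)}$ of them. In either case, $I_b(M,N) \ll_{\e} q^{3\e} R^{-1/2}$.

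Suppose next that $MN > q^2/R$ and $M \geq q/R^2$. Then $M$ and $N$ both lie in $[q/R^2,qR^2]$. Since $F_M(a) = \phi_f(x_q(a) d(q/M))$, Theorem \ref{thm:mixing} (1) applies with a test function of mean zero and norm $O(R^4)$. It gives $I_b(M,N) \ll R^4 q^{-\sigma\delta_0} \leq 1/R$.

Finally, suppose that $MN > q^2/R$ and $M < q/R^2$. Then both $M$ and $N^{\ast} \coloneqq q^2/N$ are less than $q/R$, and \eqref{eq:modularity} shows that
\[I_b(M,N) = \frac{i^{\kappa}}{q} \sum_{a \in \F_q^{\times}} F_M(a) \overline{F_{N^{\ast}}(-b\overline{a})}.\]
Replacing $a$ by $a + j$ moves the point $\Gamma u(a/q) d(1/M)$ by $u(jM/q)$. Hence $F_M$, and likewise $F_{N^{\ast}}$, changes by $O(|j|/R)$. Only the terms with $q \mid n$ contribute to $\E_a F_M(a)$, which is therefore $O(q^{-1/2})$. Lemma \ref{lem:expansion}, with $q^{\gamma} = \sqrt{R}$, now gives a power saving.
\end{proof}

\section{Generalisations}

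Proposition \ref{prop:dilates} is stronger than Theorem \ref{thm:mixing} requires. It shows that one coordinate is independent of all the others taken together as soon as it is separated from each of them individually, whatever relations those others satisfy. Once Proposition \ref{prop:two} is known, the proof uses only the bound \eqref{eq:cusp}, polynomial mixing of all orders, and the polynomial divergence of horocycle orbits. In particular, it makes no use of invariance under multiplication by auxiliary primes, which is why no condition on $q$ appears. We expect that the argument extends to any subgroup of finite index in $\SL_2(\Z)$, but we have not checked the details.

The exponent $\delta$ depends on those in \cite{LMW26} and \cite{BEG20}, and we have not made it explicit. The factor $q^{\e}$ in Theorem \ref{thm:mixing} (2) should be removable. Lastly, our method needs the map $a \mapsto ba$ to normalise the group of translations $a \mapsto a + j$. The action of the class group on CM points has no such feature, so the argument does not give a rate in the original conjecture of Michel and Venkatesh.

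\end{document}
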